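# A linear light cone for the anharmonic crystal, with a velocity independent of the initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider harmonically coupled oscillators on $\mathbb Z^d$ with a quartic on-site potential. Buttà, Caglioti, Di Ruzza and Marchioro proved that, almost surely in a stationary state, a perturbation is negligible beyond distance $t\log^\alpha t$, for $\alpha>1/2$. We prove a strictly linear light cone. It holds for every initial configuration, and its velocity depends only on the Hamiltonian. Outside the cone, the influence at distance $n$ is $O((vt/n)^{2n-1})$. The linear shape and the exponent $2n-1$ are both optimal. We also show that the finite-volume dynamics converges for all initial data, with no growth condition. The method covers on-site polynomials of any even degree $\ge4$ and isotropic vector oscillators.

## 1. Introduction

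### 1.1 The model

Each site $i\in\mathbb Z^d$ carries an oscillator $x_i=(q_i,p_i)\in\mathbb R^N\times\mathbb R^N$. Lattice distances are $\ell^1$ distances. The equations of motion are
$$
\dot q_i=p_i,\qquad \dot p_i=-\nabla U(q_i)-K\sum_{j:|j-i|=1}(q_i-q_j),\qquad K>0. \tag{1}
$$
Throughout, $U\ge0$ is a polynomial of degree $2m\ge4$. If $N\ge2$, we assume that it is a polynomial in $|q|^2$. The model of the main theorem of [1] is the case $N=1$, $m=2$.

Let $\mathcal X=(\mathbb R^{2N})^{\mathbb Z^d}$, with the product topology, and put
$$E(q,p)=1+\tfrac12|p|^2+U(q),\qquad E_i=E(x_i).$$
For finite $\Lambda\subset\mathbb Z^d$, let $\Phi^\Lambda_t$ be the flow on $\mathcal X$ obtained by keeping in (1) only the bonds with both ends in $\Lambda$. In [1] the infinite dynamics $\Phi_t$ is constructed as the limit of $\Phi_t^\Lambda$ along cubes, on a set $\mathcal X_0$ of configurations whose energies $E_j$ grow at most logarithmically in $|j|$.

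Let $f,g:\mathbb R^{2N}\to\mathbb R$ have bounded gradients, and write $f_i(x)=f(x_i)$ and $g_j(x)=g(x_j)$. The influence of site $i$ on site $j$ is measured by the Poisson bracket $\{f_i,g_j\circ\Phi_t\}$. This is the classical analogue of the commutator of Lieb and Robinson [2].

### 1.2 Previous results

Lanford, Lebowitz and Lieb [3] constructed the dynamics under growth conditions on the data. Marchioro, Pellegrinotti, Pulvirenti and Triolo [4] showed that in equilibrium the influence is negligible beyond distance $t^{4/3}$.

To my knowledge, the best bound for the quartic model is that of Buttà, Caglioti, Di Ruzza and Marchioro [1, Theorem 2.2]. Let $\omega$ be a time-invariant probability measure that is *superstable*, meaning that a small exponential moment of the energy in any cube is at most exponential in the volume of the cube. Such a measure is carried by $\mathcal X_0$. They prove that, for every $b>0$ and $\omega$-almost every $x$,
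$$
\lim_{t\to\infty}\ \sup_{j:\,|i-j|>r(t)}e^{bt}\,\big|\{f_i,g_j\circ\Phi_t\}(x)\big|=0, \tag{2}
$$
where $r(t)=t\log^\alpha t$ and $\alpha>1/2$. Buttà and Marchioro [5] extended this to anharmonic couplings, with larger powers of the logarithm. They remark, after their Theorem 2.2, that it is not clear whether a version with $r(t)=ct$ holds for such observables.

Velocities independent of the data are known for perturbations of harmonic systems with globally Lipschitz forces (Raz and Sims [6], Koot and van de Ven [7]). This excludes quartic potentials. For the Toda lattice there is a linear cone whose velocity depends on the data [8].

For the quantum version of (1), Lemm and Siebert [9] and Shang, Kim and Kuwahara [10] recently obtained cones of radius about $t^3$ under moment conditions on the state. For suitable stationary states, [10] obtains radius $t\log^2t$.

### 1.3 New results

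**Theorem 1.** There are constants $C,c>0$, depending only on $U,K,d,N$, such that the following holds for all $x\in\mathcal X$, $t\in\mathbb R$ and $\lambda\ge1$.

**(a)** The limit $x(t)=\Phi_t(x)=\lim_{\Lambda\uparrow\mathbb Z^d}\Phi^\Lambda_t(x)$ exists and solves (1), and $\Phi$ is a continuous flow on $\mathcal X$. For $j\in\Lambda$,
$$
|\Phi_t(x)_j-\Phi^\Lambda_t(x)_j|\le C\,E_j^{1/2}\,\lambda^{2-2\operatorname{dist}(j,\Lambda^c)}\,e^{c\lambda|t|}. \tag{3}
$$

**(b)** For every $j$, $\;E(x_j(t))\le C\big(E_j+|t|^{2m/(m-1)}\big)$.

**(c)** For all $i,j$, the map $x_i\mapsto x_j(t)$ is $C^1$, and
$$
\Big\|\frac{\partial x_j(t)}{\partial x_i}\Big\|\le C\,M_{ij}\,\lambda^{1-2|i-j|}\,e^{c\lambda|t|},\qquad 
M_{ij}=\min(E_i,E_j)^{\frac12}\max(E_i,E_j)^{\frac12-\frac1m}. \tag{4}
$$

The bounds (b) and (c) also hold for $\Phi^\Lambda_t$, uniformly in $\Lambda$.

On $\mathcal X_0$ this is the flow of [1], since it is the same limit. Without growth conditions, solutions of (1) need not be unique [5], and (a) selects the one given by the thermodynamic limit. Estimate (3) also controls perturbations of arbitrary size: changing $x$ in any way outside $\Lambda$ changes $x_j(t)$ by at most twice its right-hand side.

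**Corollary 2 (linear light cone).** Let $v=ec$. If $n=|i-j|\ge\max(1,v|t|)$, then for every $x\in\mathcal X$,
$$
|\{f_i,g_j\circ\Phi_t\}(x)|\le C\,\|\nabla f\|_\infty\|\nabla g\|_\infty\,M_{ij}\Big(\frac{v|t|}{n}\Big)^{2n-1}. \tag{5}
$$
Moreover, for each $b>0$, (2) holds with
$$r(t)=(v+b)\,t.$$
If $m=2$, it holds for **every** $x\in\mathcal X$. If $m>2$, it holds for every $x$ with $E_j=O(e^{|j|})$, and so on all of $\mathcal X_0$.

This removes from the theorem of [1] the logarithm, the stationarity assumption and the exceptional null set. In particular, one velocity serves all temperatures. In the quartic case $M_{ij}\le E_i^{1/2}$, so for compactly supported $f$ the bound (5) is uniform over the whole phase space.

**Theorem 3 (optimality).** Let $N=1$, let $q_*$ minimize $U$, and let $x^*_i=(q_*,0)$ for all $i$. Let $u_j(t)=\partial q_j(t)/\partial q_0$, evaluated at $x^*$.

1. There is $v_0>0$ such that $\limsup_{t\to\infty}t^{d/2}\sup_{|j|>v_0t}|u_j(t)|>0$.
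2. For every $V>0$ there is $b>0$ such that $\sup_{|j|>Vt}|u_j(t)|\ge e^{-bt}$ for all large $t$.
3. For $j=(n,0,\dots,0)$ with $n\ge1$, $\;\dot u_j(t)\sim K^nt^{2n-1}/(2n-1)!$ as $t\to0$.

The Dirac mass at $x^*$ is time-invariant and superstable. Also $u_j(t)=\{f_0,g_j\circ\Phi_t\}(x^*)$ if $f=-p$ and $g=q$ near $(q_*,0)$. So no sublinear cone is possible in the setting of [1], and the exponent in (5) cannot be increased. Corollary 2 and item 2 also determine the exact range of validity of the statement in [1]:

> The limit (2) holds for all $f,g$ and all $b>0$, almost surely in every time-invariant superstable state, if and only if $r(t)/t\to\infty$.

We do not treat anharmonic couplings or the quantum model, and we do not optimize the constant $v$.

### 1.4 The method

The logarithm in [1] comes from the size of $U''$ at sites of high energy. However, an isolated oscillator does not separate orbits exponentially. It only shears them, and if variations are measured by frequency and phase, the shear rate is bounded at all energies. Section 2 builds a norm that expresses this.

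In that norm, a neighbour of comparable or smaller amplitude is a bounded perturbation. A neighbour of much larger amplitude exerts a large force, but the force oscillates rapidly. We absorb it into a shift of the momentum.

Shifting a momentum by a corrector that solves a Poisson equation for the fast oscillator is an idea I take from Hairer and Mattingly [11]. Here the shift is cut off according to the *ratio* of the two amplitudes, and it is defined implicitly at all sites at once. These two choices make the estimates close with no assumption on the energies (Section 3). A scaling argument then gives Theorem 1.

## 2. One oscillator

In Sections 2 and 3, constants depend only on $U$ and $N$. Fix a smooth $\chi:\mathbb R\to[0,1]$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$.

Let $U_\epsilon(q)=\epsilon^{2m}U(q/\epsilon)$. This is a nonnegative polynomial in $(\epsilon,q)$, and $U_0(q)=\gamma|q|^{2m}$ with $\gamma>0$. For $z=(q,p)$ and $|\epsilon|\le1$, set
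$$
h=h_\epsilon(z)=\tfrac12|p|^2+U_\epsilon(q),\qquad a=(1+h)^{1/(2m)},\qquad \rho=a^{m-1}.
$$
Then $|q|\le Ca$ and $|p|\le Ca^m$. One should think of $a$ as the amplitude and of $\rho$ as the frequency.

Let $X(z)=(p,-\nabla U_\epsilon(q))$, regarded also as a derivation, and let $\varphi_t=\varphi^\epsilon_t$ be its flow. An $N\times N$ matrix acts on $z$ by acting on both $q$ and $p$.

**Lemma 4.** There is $\epsilon_0\in(0,\frac12)$ such that
$$\Sigma=\{(z,\epsilon):h_\epsilon(z)=1,\ |\epsilon|<2\epsilon_0\}$$
is a smooth manifold carrying smooth functions $T>0$, $B$ with values in the antisymmetric $N\times N$ matrices, and $\phi_0,\psi_0$ with values in $\mathbb R^N$, such that
$$
XT=0,\qquad XB=0,\qquad \varphi_T(z)=e^Bz,\qquad X\phi_0=q-\epsilon\psi_0 .
$$

*Proof for $N=1$.* For small $\epsilon$, the curve $\{h_\epsilon=1\}$ is a single regular periodic orbit. Its period $T$ is smooth in $\epsilon$ by the implicit function theorem. Take $B=0$.

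The time average $\bar q$ of $q$ over the orbit is smooth in $\epsilon$. It vanishes at $\epsilon=0$ because $U_0$ is even. Hence $\bar q=\epsilon\psi_0$ with $\psi_0$ smooth. Write $q(t)$ for the position component of $\varphi_t(z)$, and put $\phi_0=T^{-1}\int_0^Tt\,q(t)\,dt$. Then $X\phi_0=T^{-1}\int_0^Tt\,\dot q(t)\,dt=q-\bar q$. ∎

The case $N\ge2$ is proved in Section 6. It is not needed for the model of [1].

For a tangent vector $\xi=(\xi^q,\xi^p)$ at $z$, put
$$|\xi|_z=a^{-1}|\xi^q|+a^{-m}|\xi^p|.$$
For a smooth function $F$ of $z$, which may depend on $\epsilon$, write $F\in S^r$ if for every $k\ge0$
$$|D^kF(z)(\xi_1,\dots,\xi_k)|\le C_k\,a^r\,|\xi_1|_z\cdots|\xi_k|_z,$$
uniformly in $z$ and in $\epsilon\in[0,\epsilon_0]$.

Directly from the definition, $q\in S^1$, $p\in S^m$ and $h\in S^{2m}$. The product and chain rules give $S^rS^{r'}\subset S^{r+r'}$ and $a^r\in S^r$. They also show that a smooth function of elements of $S^0$ lies in $S^0$, provided these range in a compact subset of its domain.

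**Lemma 5.** The following holds uniformly in $\epsilon\in[0,\epsilon_0]$.

**(a)** There are $\phi\in S^{2-m}$ and $\psi\in S^0$ with $X\phi=q-\psi$.

**(b)** There are norms $\|\cdot\|_z$ satisfying
$$C^{-1}|\xi|_z\le\|\xi\|_z\le C\rho\,|\xi|_z \tag{6}$$
with the following property. If $z(t)$ and $\xi(t)$ are $C^1$ curves with
$$\dot z=X(z)+w,\qquad \dot\xi=DX(z)\xi+\zeta,$$
then $\|\xi\|_z$ is locally Lipschitz in $t$, and almost everywhere
$$
\Big|\frac d{dt}\|\xi\|_z\Big|\le C\big(1+\rho|w|_z\big)\|\xi\|_z+C\rho|\zeta|_z. \tag{7}
$$

*Proof.* On $\{h\ge1\}$ define
$$A=h^{1/(2m)},\qquad \hat z=(q/A,\;p/A^m),\qquad\hat\epsilon=\epsilon/A.$$
Then $A$ is comparable to $a$, and $(\hat z,\hat\epsilon)$ ranges in a compact subset of $\Sigma$. For $F$ smooth on $\Sigma$, the function $\hat F(z)=F(\hat z,\hat\epsilon)$ satisfies the $S^0$ bounds on $\{h\ge1\}$. Since $XA=0$ and $U_\epsilon(A\hat q)=A^{2m}U_{\hat\epsilon}(\hat q)$, we have
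$$X\hat F=A^{m-1}\,\widehat{XF}. \tag{8}$$

(a) Take $\phi=\chi(h)A^{2-m}\hat\phi_0$. By (8), $X\phi=\chi(h)(q-\epsilon\hat\psi_0)$. So $\psi=(1-\chi(h))q+\epsilon\chi(h)\hat\psi_0$, which lies in $S^0$.

(b) *Definition of the norm.* On $\Sigma$ put $Z_0(z;\theta)=e^{-\theta B}\varphi_{\theta T}(z)$. The rotation $e^B$ commutes with the flow, so $Z_0$ is $1$-periodic in $\theta$. Moreover $Z_0(\varphi_tz;\theta)=e^{tB/T}Z_0(z;\theta+t/T)$, so $XZ_0=T^{-1}(\partial_\theta+B)Z_0$. Define
$$
Z=\chi(h/2)\hat Z_0,\qquad \nu=\chi(h)A^{m-1}/\hat T,\qquad\Omega=\nu\hat B,
$$
$$
I=(\rho,\nu,\Omega),\qquad Y=(1-\chi(h/6))\,z .
$$
Then $I\in S^{m-1}$, and $Y,\ XY,\ Z,\ \partial_\theta Z\in S^0$ uniformly in $\theta$. By (8),
$$XI=0,\qquad XZ=(\nu\partial_\theta+\Omega)Z. \tag{9}$$
With $D$ the derivative in $z$ and $L^2=L^2(\mathbb R/\mathbb Z,d\theta)$, set
$$\|\xi\|_z=|DI\,\xi|+\|DZ\,\xi\|_{L^2}+|DY\xi|.$$

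*Proof of (6).* The upper bound follows from the classes just listed. For $h\le5$ the lower bound holds because $DY\xi=\xi$.

Let $h\ge5$. Since $m>1$, we have $|DA\,\xi|/A\le C|D\rho\,\xi|$. Also $\nu\ge C^{-1}$, and the functions $\hat T=A^{m-1}/\nu$, $\hat B=\Omega/\nu$ and $\hat\epsilon=\epsilon/A$ are bounded. Hence
$$|DA\,\xi|/A+|D\hat T\xi|+|D\hat B\xi|+|D\hat\epsilon\,\xi|\le C|DI\,\xi|.$$
For each $\theta\in[0,1]$,
$$\hat z=\varphi^{\hat\epsilon}_{-\theta\hat T}\big(e^{\theta\hat B}Z(z;\theta)\big).$$
The right side is a fixed smooth function of the bounded quantities $\theta,\hat\epsilon,\hat T,\hat B,Z$. Differentiating in $z$ and integrating in $\theta$ gives $|D\hat z\,\xi|\le C\|\xi\|_z$. Finally $|\xi|_z\le C(|D\hat z\,\xi|+|DA\,\xi|/A)$, which proves (6).

*Proof of (7).* For any smooth $F$,
$$\frac d{dt}(DF\,\xi)=D(XF)\,\xi+D^2F(w,\xi)+DF\,\zeta.$$
For $F=I,Z,Y$, the last two terms are at most $C\rho(|w|_z|\xi|_z+|\zeta|_z)$. The first term vanishes for $F=I$, and it is at most $C|\xi|_z$ for $F=Y$. For $F=Z$, (9) gives
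$$D(XZ)\,\xi=(\nu\partial_\theta+\Omega)(DZ\,\xi)+(D\nu\,\xi)\,\partial_\theta Z+(D\Omega\,\xi)\,Z.$$
The operator $\nu\partial_\theta+\Omega$ is antisymmetric in $L^2$. So the first summand does not contribute to the derivative of $\|DZ\,\xi\|_{L^2}$. The other two summands are at most $C|DI\,\xi|$. Together with (6), this proves (7). ∎

## 3. Weakly coupled oscillators at arbitrary energies

Fix $\epsilon\in[0,\epsilon_0]$ and a finite set $\Lambda\subset\mathbb Z^d$. Consider
$$
\dot q_i=p_i,\qquad\dot p_i=-\nabla U_\epsilon(q_i)+\sum_{j\in\Lambda}J_{ij}q_j\qquad(i\in\Lambda), \tag{10}
$$
where the real matrix $J$ satisfies
$$J_{ij}=0\ \text{ if }|i-j|>1,\qquad\max_i\sum_j|J_{ij}|\le\eta. \tag{11}$$
Diagonal entries are allowed. Solutions are global, because $\sum_i(1+h(x_i))$ grows at most exponentially.

**Proposition 6.** There are $\eta_0\in(0,1]$ and $C$, depending only on $U$ and $N$, such that the following holds whenever $\sigma\ge1$ and $\eta\sigma\le\eta_0$.

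**(a)** $\rho(x_j(t))\le C\big(\rho(x_j(0))+|t|\big)$.

**(b)** Let $x(0)$ and $J$ depend smoothly on a real parameter, subject to (11), and let $\delta$ denote the derivative in that parameter. Put $\beta_i=\sum_j|\delta J_{ij}|$. Suppose that $\delta x_i(0)=0$ and $\beta_i=0$ for $i$ outside a nonempty set $Q\subset\Lambda$. Then
$$
|\delta x_j(t)|_{x_j(t)}\le Ce^{C|t|}\,\sigma^{-\operatorname{dist}(j,Q)}\max_{i\in Q}\Big(\rho(x_i(0))\,|\delta x_i(0)|_{x_i(0)}+\beta_i\Big).
$$

*Proof.* The constants $C$ below do not depend on $\eta_0$, which we decrease finitely many times.

**Step 1: splitting the force.** For two points $z$ and $z'=(q',p')$, write $a=a(z)$ and $a'=a(z')$. Define
$$
\Pi(z,z')=\chi(a'/a)\,\phi(z'),\qquad\Gamma(z,z')=\big(1-\chi(a'/a)\big)q'+\chi(a'/a)\,\psi(z').
$$
Both $a$ and $a'$ are conserved by the uncoupled flow. So Lemma 5(a) gives
$$D\Pi(z,z')\big(X(z),X(z')\big)=q'-\Gamma(z,z'). \tag{12}$$

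Measure pairs of tangent vectors by $|\xi|_z+|\xi'|_{z'}$. In the associated multilinear norms,
$$\|D^k\Pi\|\le Ca^{2-m},\qquad\|D^k\Gamma\|\le Ca\qquad(k=0,1,2). \tag{13}$$
To see this, note first that $\chi(a'/a)$ has bounded derivatives in these norms, since $a'/a\in[1,2]$ wherever they are nonzero. On the support of $\chi(a'/a)$ we have $a'\ge a$, hence $(a')^{2-m}\le a^{2-m}$ because $m\ge2$. On the support of $1-\chi(a'/a)$ we have $a'\le2a$. Now (13) follows from $\phi\in S^{2-m}$, $q\in S^1$ and $\psi\in S^0$.

The bounds (13) do not involve $a'$. This is what makes the argument uniform in the energies.

**Step 2: new momenta.** Define $z_i=(q_i,\bar p_i)$ implicitly by
$$p_i=\bar p_i+\sum_jJ_{ij}\,\Pi(z_i,z_j). \tag{14}$$
By (13), the sum is bounded by $C\eta$. For fixed $q$, it is also $C\eta$-Lipschitz in $\bar p$ in the maximum norm. For small $\eta_0$, the contraction principle and the implicit function theorem give a unique solution $z$, smooth in $(x,J)$. Moreover $|p_i-\bar p_i|\le1$. Hence $a(z_i)$ and $a(x_i)$ are comparable, and so are $|\cdot|_{z_i}$ and $|\cdot|_{x_i}$.

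Abbreviate $a_i=a(z_i)$, $|\cdot|_i=|\cdot|_{z_i}$ and $\|\cdot\|_i=\|\cdot\|_{z_i}$, and put
$$[\xi]_i=\rho(z_i)\,|\xi|_i=a_i^{m-2}|\xi^q|+a_i^{-1}|\xi^p|\ \ge\ |\xi|_i .$$

Along a solution of (10), define $w_i$ by
$$\dot z_i=X(z_i)+w_i. \tag{15}$$
Then $w_i^q=p_i-\bar p_i$ and $w_i^p=\sum_jJ_{ij}\big(q_j-\frac d{dt}\Pi(z_i,z_j)\big)$. By (12), (14) and (15),
$$
w_i=\sum_jJ_{ij}G_{ij},\qquad G_{ij}=\Big(\Pi,\ \ \Gamma-D\Pi\,(w_i,w_j)\Big), \tag{16}
$$
where $\Pi$, $\Gamma$ and $D\Pi$ are evaluated at $(z_i,z_j)$.

By (13), $[G_{ij}]_i\le C(1+[w_i]_i+[w_j]_j)$. The number $W=\max_i[w_i]_i$ is finite because $\Lambda$ is finite, and it satisfies $W\le C\eta(1+W)$. For small $\eta_0$ we conclude that, at all times,
$$[w_i]_i\le1,\qquad[G_{ij}]_i\le C. \tag{17}$$
Since $X\rho=0$ and $\rho\in S^{m-1}$, we get $|\frac d{dt}\rho(z_i)|=|D\rho\,w_i|\le C[w_i]_i\le C$. This proves (a).

**Step 3: variations.** Put $\xi_i=\delta z_i$ and $\zeta_i=\delta w_i$. By (15), $\dot\xi_i=DX(z_i)\xi_i+\zeta_i$. Differentiating (16) gives $\zeta_i=\sum_j(\delta J_{ij}\,G_{ij}+J_{ij}\,\delta G_{ij})$, where
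$$
\delta G_{ij}=\Big(D\Pi(\xi_i,\xi_j),\ \ D\Gamma(\xi_i,\xi_j)-D^2\Pi\big((\xi_i,\xi_j),(w_i,w_j)\big)-D\Pi(\zeta_i,\zeta_j)\Big).
$$
By (13) and (17),
$$[\zeta_i]_i\le C\beta_i+C\eta\max_{|j-i|\le1}\big(|\xi_j|_j+[\zeta_j]_j\big).$$

For a family $y=(y_i)$ of nonnegative numbers, write $\langle y\rangle=\max_i\sigma^{\operatorname{dist}(i,Q)}y_i$. Neighbouring weights differ by a factor of at most $\sigma$, and $\eta\sigma\le\eta_0$. Therefore
$$\langle[\zeta]\rangle\le C\langle\beta\rangle+C\eta_0\big(\langle|\xi|\rangle+\langle[\zeta]\rangle\big).$$
If $C\eta_0\le1/3$, this yields
$$\langle[\zeta]\rangle\le C\langle\beta\rangle+\tfrac12\langle|\xi|\rangle. \tag{18}$$

By (7) and (17), $\big|\frac d{dt}\|\xi_i\|_i\big|\le C\|\xi_i\|_i+C[\zeta_i]_i$. Integrate this, take the weighted maximum, and use (18) and (6). For $\mathcal N(t)=\langle\|\xi(t)\|\rangle+\langle\beta\rangle$ we obtain $\mathcal N(t)\le\mathcal N(0)+C\big|\int_0^t\mathcal N\big|$. By Gronwall's lemma,
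$$\mathcal N(t)\le e^{C|t|}\mathcal N(0). \tag{19}$$

**Step 4: back to $x$.** We have $\delta x_i=\xi_i+(0,\zeta_i^q)$, and $[(0,\zeta_i^q)]_i=a_i^{-1}|\zeta_i^q|\le[\zeta_i]_i$.

At time $0$, (18) gives
$$\langle[\xi]\rangle\le\langle[\delta x]\rangle+C\langle\beta\rangle+\tfrac12\langle[\xi]\rangle.$$
By (6), it follows that $\mathcal N(0)\le C\big(\langle[\delta x(0)]\rangle+\langle\beta\rangle\big)$. Only sites of $Q$ contribute to the right side, and they have weight $1$.

At time $t$, (18) and (6) give
$$\langle|\delta x(t)|\rangle\le\langle|\xi|\rangle+\langle[\zeta]\rangle\le C\mathcal N(t).$$
Combining these two bounds with (19) proves (b). ∎

## 4. Proofs of Theorem 1 and Corollary 2

From now on, constants may also depend on $K$ and $d$.

### 4.1 Scaling

Consider a finite system
$$\ddot q_i=-\nabla U(q_i)+\sum_jJ_{ij}q_j,$$
where $J$ satisfies (11) with $4dK$ in place of $\eta$. This includes the matrices $J^\Lambda$ that define $\Phi^\Lambda$, and their convex combinations.

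Fix $\lambda_0\ge1$ with $\lambda_0^{-1/(m-1)}\le\epsilon_0$ and $4dK\lambda_0^{-2}\le\eta_0$. Given $\lambda\ge1$, put
$$
R=(\lambda_0\lambda)^{1/(m-1)},\qquad\tilde q=q/R,\qquad\tilde p=p/R^m,\qquad\tilde t=\lambda_0\lambda\,t.
$$
The rescaled variables solve (10) with $\epsilon=1/R$ and coupling $\tilde J=(\lambda_0\lambda)^{-2}J$. So Proposition 6 applies with $\sigma=\lambda^2$.

We have $a(\tilde x_i)=\alpha_i/R$, where $\alpha_i=(R^{2m}+E(x_i)-1)^{1/(2m)}$. Thus
$$
\max\big(R,\,E(x_i)^{1/(2m)}\big)\le\alpha_i\le R\,E(x_i)^{1/(2m)},\qquad
|\delta\tilde x_i|_{\tilde x_i}=\frac{|\delta q_i|}{\alpha_i}+\frac{|\delta p_i|}{\alpha_i^m}.
$$
Proposition 6(a) with $\lambda=1$ gives Theorem 1(b) for these finite systems. In particular,
$$E(x_j(t))\le Ce^{|t|}E_j. \tag{20}$$

To translate Proposition 6(b), note that $\tilde\beta_i=R^{2-2m}\beta_i\le R^{-m}\beta_i$, and that
$$
|\delta x_j(t)|\le R^mE(x_j(t))^{1/2}\,|\delta\tilde x_j(\tilde t)|_{\tilde x_j(\tilde t)}.
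$$
At time $0$,
$$
\rho(\tilde x_i)\,|\delta\tilde x_i|_{\tilde x_i}=R^{1-m}\big(\alpha_i^{m-2}|\delta q_i|+\alpha_i^{-1}|\delta p_i|\big)\le R^{-1}E_i^{\frac12-\frac1m}|\delta q_i|+R^{-m}|\delta p_i|.
$$
Using (20) and $R^{m-1}=\lambda_0\lambda$, we arrive at
$$
|\delta x_j(t)|\le C\,E_j^{1/2}\,e^{c\lambda|t|}\,\lambda^{-2\operatorname{dist}(j,Q)}\max_{i\in Q}\Big(\lambda E_i^{\frac12-\frac1m}|\delta q_i(0)|+|\delta p_i(0)|+\beta_i\Big). \tag{21}
$$

### 4.2 The infinite-volume limit

Let $j\in\Lambda\subset\Lambda'$. On $\Lambda'$, use the couplings $(1-s)J^\Lambda+sJ^{\Lambda'}$ for $s\in[0,1]$, with fixed initial data.

Then $\beta_i\le8dK$, and $\beta_i$ vanishes outside $Q=\{i\in\Lambda':\operatorname{dist}(i,\Lambda^c)\le1\}$. Also $\operatorname{dist}(j,Q)\ge\operatorname{dist}(j,\Lambda^c)-1$. Integrating (21) in $s$ gives (3) with $\Phi^{\Lambda'}$ in place of $\Phi$.

Taking $\lambda=2$, we see that $\Phi^\Lambda_t(x)_j$ converges as $\Lambda\uparrow\mathbb Z^d$, uniformly on sets where $|t|$ and $E_j$ are bounded. The limit is therefore jointly continuous in $(t,x)$. Moreover,
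$$\Phi_t^{\Lambda_l}(x^l)\to\Phi_t(x)\qquad\text{whenever }x^l\to x\text{ and }\Lambda_l\uparrow\mathbb Z^d, \tag{22}$$
coordinatewise and locally uniformly in $t$. The group law, the integral form of (1), estimate (3) and the energy bound all pass to the limit. This proves (a) and (b).

### 4.3 The Jacobian in finite volume

Let $n=|i-j|$ and $\mathcal E=Ce^{c\lambda|t|}\lambda^{-2n}$. For the flow $\Phi^\Lambda$, estimate (21) with $Q=\{i\}$ gives
$$
\Big\|\frac{\partial x_j(t)}{\partial p_i}\Big\|\le\mathcal E\,E_j^{\frac12},\qquad
\Big\|\frac{\partial x_j(t)}{\partial q_i}\Big\|\le\mathcal E\,\lambda\,E_j^{\frac12}E_i^{\frac12-\frac1m}. \tag{23}
$$

The flow is symplectic. If its Jacobian has $(q,p)$-blocks $\begin{pmatrix}\mathsf a&\mathsf b\\ \mathsf c&\mathsf d\end{pmatrix}$, then the inverse is $\begin{pmatrix}\mathsf d^T&-\mathsf b^T\\-\mathsf c^T&\mathsf a^T\end{pmatrix}$. Hence
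$$
\Big\|\frac{\partial q_j(t)}{\partial x_i}\Big\|=\Big\|\frac{\partial x_i}{\partial p_j(t)}\Big\|,\qquad
\Big\|\frac{\partial p_j(t)}{\partial x_i}\Big\|=\Big\|\frac{\partial x_i}{\partial q_j(t)}\Big\|,
$$
where the right sides are derivatives of $\Phi^\Lambda_{-t}$ at $x(t)$. Apply (23) to this backward flow and use (20). After enlarging $C$ and $c$,
$$
\Big\|\frac{\partial q_j(t)}{\partial x_i}\Big\|\le\mathcal E\,E_i^{\frac12},\qquad
\Big\|\frac{\partial p_j(t)}{\partial x_i}\Big\|\le\mathcal E\,\lambda\,E_i^{\frac12}E_j^{\frac12-\frac1m}. \tag{24}
$$
The better of (23) and (24) gives (4) for $\Phi^\Lambda$.

### 4.4 Differentiability of the limit

Along $x(t)=\Phi_t(x)$, consider the variational equation
$$\ddot u_k=-D^2U(q_k(t))\,u_k-K\sum_{|k'-k|=1}(u_k-u_{k'}),\qquad k\in\mathbb Z^d. \tag{25}$$
Call a solution *decaying* if $\sum_k\sup_{|t|\le\tau}|u_k(t)|<\infty$ for every $\tau>0$.

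*Existence.* Fix a site $i$ and a vector $y\in\mathbb R^{2N}$. Let $x^l\to x$ and $\Lambda_l\uparrow\mathbb Z^d$. Let $(u^l(t),\dot u^l(t))$ be the derivative of $\Phi_t^{\Lambda_l}$ at $x^l$, in the direction $y$ at site $i$.

By the first bound in (24), $|u^l_k(t)|\le C'4^{-|k-i|}$ on bounded time intervals, with $C'$ independent of $k$ and $l$. The finite-volume variational equations and (22) then bound $\ddot u_k^l$ for each fixed $k$. By the Arzelà–Ascoli theorem, every subsequence has a further subsequence along which all $(u_k^l,\dot u_k^l)$ converge locally uniformly in $t$. The limit is a decaying solution of (25), with initial data $y$ at site $i$ and zero elsewhere.

*Uniqueness.* Let $u$ be a decaying solution with zero initial data. Fix a time $\tau$, a site $j$ and $y'\in\mathbb R^N$. The construction above, started from $\Phi_\tau(x)$, gives a decaying solution $u'$ with $u'(\tau)=0$ and $\dot u'_k(\tau)=\delta_{jk}y'$. Since $D^2U$ is symmetric,
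$$
\frac d{dt}\sum_{|k|\le L}\big(u_k\cdot\dot u_k'-\dot u_k\cdot u'_k\big)=K\sum_{\substack{|k|\le L<|k'|\\|k-k'|=1}}\big(u_k\cdot u'_{k'}-u_{k'}\cdot u'_k\big).
$$
Integrate from $0$ to $\tau$ and let $L\to\infty$. The right side tends to zero, so $u_j(\tau)\cdot y'=0$. Thus $u=0$.

It follows that the whole sequence $(u^l_k,\dot u_k^l)$ converges, to a limit that does not depend on the sequence $x^l\to x$. Hence $\partial\Phi^{\Lambda_l}_t(x)_j/\partial x_i$ converges locally uniformly in $x_i$. Therefore $\Phi_t(x)_j$ is $C^1$ in $x_i$, its derivative is given by the decaying solution of (25), and (4) passes to the limit. Theorem 1 is proved. ∎

### 4.5 Proof of Corollary 2

By the chain rule,
$$|\{f_i,g_j\circ\Phi_t\}(x)|\le\|\nabla f\|_\infty\|\nabla g\|_\infty\,\|\partial x_j(t)/\partial x_i\|.$$
Estimate (5) is trivial for $t=0$. Otherwise take $\lambda=n/(c|t|)\ge1$ in (4), and use $e^n\le e^{2n-1}$.

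For the second claim, the assumptions on $x$ give
$$M_{ij}\le E_i^{1/2}E_j^{1/2-1/m}\le C(x,i)\,e^{n/2}.$$
Take $\lambda=e$ in (4). For $n>(v+b)t$,
$$e^{bt}\,\|\partial x_j(t)/\partial x_i\|\le C'(x,i)\,e^{(v+b)t-3n/2}\le C'(x,i)\,e^{-(v+b)t/2},$$
which tends to $0$. ∎

## 5. Proof of Theorem 3

Let $\mu=U''(q_*)\ge0$, and let $\Delta$ be the lattice Laplacian. At $x^*$, the relevant decaying solution of (25) is
$$u(t)=\sum_{l\ge0}\frac{t^{2l}}{(2l)!}(K\Delta-\mu)^l\delta_0. \tag{26}$$
At the site $(n,0,\dots,0)$, the vector $(K\Delta-\mu)^l\delta_0$ vanishes for $l<n$ and equals $K^n$ for $l=n$. This proves item 3.

The Fourier transform of $u(t)$ is $\cos(t\varpi(k))$, where $\varpi(k)^2=\mu+2K\sum_{s=1}^d(1-\cos k_s)$. Hence $\sum_ju_j^2\le1$, and
$$\sum_jj_1^2\,u_j(t)^2=t^2\int_{[-\pi,\pi]^d}(\partial_1\varpi)^2\sin^2(t\varpi)\,\frac{dk}{(2\pi)^d}.$$
The function $\partial_1\varpi$ is bounded and nonzero almost everywhere. So the time average of the integral converges to a positive number, which we call $4v_0^2$. Along some sequence $t\to\infty$, the sum is therefore at least $3v_0^2t^2$.

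The sites with $|j|\le v_0t$ contribute at most $v_0^2t^2$. The sites with $|j|>vt$ contribute $o(1)$, by (4) with $\lambda=e$. So, for large $t$ in the sequence,
$$\sum_{v_0t<|j|\le vt}u_j(t)^2\ge v_0^2/v^2.$$
This sum has $O(t^d)$ terms, which proves item 1.

For item 2, choose $y>0$ so large that $\Upsilon=\sqrt{2K(\cosh y-1)-\mu}$ is real and exceeds $Vy$. By (26),
$$\sum_ju_j(t)\,e^{yj_1}=\cosh(\Upsilon t).$$
The sites with $|j|\le Vt$ contribute $O(t^de^{Vyt})=o(e^{\Upsilon t})$. Take $\lambda=e^{1+y/2}$ in (4), and let $V'=V+c\lambda$. Then the sites with $|j|>V't$ contribute $o(1)$.

So for all large $t$, the $O(t^d)$ sites with $Vt<|j|\le V't$ contribute at least $1$. One of them satisfies $|u_j(t)|\ge e^{-(yV'+1)t}$. ∎

## 6. Proof of Lemma 4 for $N\ge2$

Write $U_\epsilon(q)=P_\epsilon(|q|^2)$, so that $P_0(s)=\gamma s^m$. For small $\epsilon$, the value $1$ is a regular value of $h_\epsilon$, and $z\neq0$ on $\Sigma$. The angular momentum $\mathsf L=pq^T-qp^T$ and its size $\ell=(|q|^2|p|^2-(q\cdot p)^2)^{1/2}$ are conserved. The set $\{\ell>0\}$ is dense in $\Sigma$.

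**The radial period.** On $\Sigma$, the variable $s=|q|^2$ satisfies
$$
\ddot s=-\mathcal V_\epsilon'(s),\qquad\tfrac12\dot s^2+\mathcal V_\epsilon(s)=-2\ell^2\le0,\qquad\mathcal V_\epsilon(s)=4s(P_\epsilon(s)-1).
$$
On $[0,\infty)$, the function $\mathcal V_0$ has two simple zeros and one critical point, a nondegenerate minimum between them. This persists for small $\epsilon$. So $(s,\dot s)$ lies in the open planar region filled by a nondegenerate centre and the closed orbits around it.

Let $T_1$ be the minimal period of $s(t)$, defined at the centre as the period of small oscillations. We check that it is smooth. By the Morse lemma with parameters, write $s=s_\epsilon(y)$, where $y^2/2$ is the height of $\mathcal V_\epsilon(s)$ above its value at the centre. The period at height $r^2/2$ is $\int_0^{2\pi}s_\epsilon'(r\sin\vartheta)\,d\vartheta$. This is smooth and even in $r$, hence smooth in $(r^2,\epsilon)$. Thus $T_1$ is a smooth conserved function on $\Sigma$.

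**The rotation.** Each component of $q(t)$ solves $\ddot y=-2P'_\epsilon(s(t))\,y$. Let $\mathsf M$ be the $2\times2$ transfer matrix of this equation over $[0,T_1]$. It is smooth on $\Sigma$, and $\varphi_{T_1}(z)=\mathsf Mz$, where $\mathsf M$ acts on the pair $(q,p)$. In the same sense,
$$
\mathsf Lz=\mathsf Gz,\qquad\mathsf G=\begin{pmatrix}-q\cdot p&|q|^2\\-|p|^2&q\cdot p\end{pmatrix}\ne0 .
$$

If $\ell>0$, then $\varphi_{T_1}(z)$ is $z$ rotated in the plane of motion through the angle $\Theta=\int_0^{T_1}\ell\,s^{-1}dt$. In that plane, $\mathsf L/\ell$ is the rotation by $\pi/2$. Since $q$ and $p$ are linearly independent,
$$\mathsf M=k_0\,\mathrm{Id}+k_1\mathsf G,\qquad k_0=\cos\Theta,\qquad k_1\ell=\sin\Theta.$$
The formulas $k_0=\frac12\operatorname{tr}\mathsf M$ and $k_1=\operatorname{tr}(\mathsf G^T\mathsf M)/\operatorname{tr}(\mathsf G^T\mathsf G)$ extend $k_0$ and $k_1$ smoothly to $\Sigma$. By density, they are conserved and $\mathsf M=k_0\,\mathrm{Id}+k_1\mathsf G$ everywhere.

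**Nonresonance.** We claim that $k_0<1$ on $\Sigma$ if $\epsilon_0$ is small. By compactness it suffices to treat $\epsilon=0$. There are three cases.

- If $\ell=0$, the motion is along a line through the origin, and $T_1$ is half its period. Then $\mathsf Mz=-z$ and $\mathsf Gz=0$, so $k_0=-1$.
- On a circular orbit, the squared angular velocity is $2m\gamma s^{m-1}$, and $\mathcal V_0''(s)=4m(m+1)\gamma s^{m-1}$. So $\Theta=2\pi/\sqrt{2m+2}$.
- Otherwise, $u=1/|q|$, as a function of the polar angle, solves Binet's equation $u''+u=2m\gamma\ell^{-2}u^{-2m-1}$. Then $u'$ is a nontrivial solution of an equation $y''+Wy=0$ with $W>1$, and it has exactly two zeros per radial period. By Sturm's comparison theorem, consecutive zeros are less than $\pi$ apart. So $0<\Theta<2\pi$.

This proves the claim.

**Conclusion.** Define
$$\kappa=-\frac2\ell\arctan\frac{k_1\ell}{1-k_0},\qquad\mathsf R=-e^{\kappa\mathsf L}.$$
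Since $y^{-1}\arctan y$ is a smooth function of $y^2$, both extend to smooth conserved functions on $\Sigma$.

For $\ell>0$ we have $k_1\ell/(1-k_0)=\cot(\Theta/2)$, so $\kappa\ell\equiv\Theta-\pi\pmod{2\pi}$. Hence $\varphi_{T_1}(z)=\mathsf Rz$, and by density this holds on all of $\Sigma$.

If $\ell>0$, the eigenvalues of $\mathsf R$ are among $-1$ and $e^{\pm i\Theta}$. If $\ell=0$, then $\mathsf R=-\mathrm{Id}$. In both cases $\mathsf R-\mathrm{Id}$ is invertible. Set
$$
T=2T_1,\qquad B=2\kappa\mathsf L,\qquad\psi_0=0,\qquad\phi_0=(\mathsf R-\mathrm{Id})^{-1}\int_0^{T_1}q(t)\,dt .
$$
Then $\varphi_T(z)=\mathsf R^2z=e^Bz$, and $X\phi_0=(\mathsf R-\mathrm{Id})^{-1}(q(T_1)-q)=q$. ∎
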